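\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{Effective detection of canonical threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pluricanonical forms of one universal degree decide whether a threefold singularity is canonical. We prove this, together with a uniform asymptotic formula for Kn\"oller's plurigenera in dimension three.
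\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper settles, in dimension three, the problem of recognising canonical singularities from pluricanonical forms of bounded degree.

Let $X$ be a normal variety and let $g\colon W\to X$ be a resolution. We say that the \emph{$m$-canonical forms on $X$ extend} if $g_*\cO_W(mK_W)=\cO_X(mK_X)$. When $K_X$ is $\QQ$-Cartier, this holds for every $m$ exactly when $X$ is canonical. At an isolated singularity $(X,x)$ of dimension $n$, the failure of extension is measured by Kn\"oller's plurigenera \cite{Knoller} and by the associated volume \cite{Fulger}:
$$\gamma_m(X,x)=\dim \frac{\cO_X(mK_X)_x}{(g_*\cO_W(mK_W))_x},\qquad \vol_\gamma(X,x)=\limsup_{m\to\infty}\frac{\gamma_m(X,x)}{m^n/n!}.$$
Ishii \cite{Ishii} showed that either all the $\gamma_m$ vanish or they grow like $m^n$, and Fulger \cite{Fulger} showed that the upper limit is a limit. These results concern a fixed singularity and give no bound on the degree in which the first pole appears.

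For surfaces such bounds are classical. Any single $m\ge 3$ detects Du Val singularities, by vanishing on the minimal resolution, and the non-zero volumes are bounded away from zero \cite{ChenIshii}. Okuma \cite{Okuma} gave similar finite criteria in terms of $L^2$-plurigenera. There is also a global model for the question: pluricanonical maps of varieties of general type are birational in bounded degree \cite{HM,Takayama,Tsuji}, and for threefolds Chen and Hacon \cite{ChenHacon} bounded the plurigenera uniformly from below in terms of the volume.

The local question in dimension $n$ contains the gap case of Shokurov's ACC conjecture. Indeed, if all the discrepancies of $X$ are greater than $-1/m$, then the $m$-canonical forms extend. For threefolds the gap was established by Jiang \cite{Jiang}, and Liu and Xiao \cite{LiuXiao} proved that a non-canonical threefold has a discrepancy which is at most $-1/13$. A negative discrepancy yields a form with a pole once $mK_X$ is Cartier. However, the index of $K_X$ is unbounded, and $K_X$ need not be $\QQ$-Cartier at all.

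\medskip

We obtain a degree which does not depend on the singularity:

\begin{theorem}\label{t_main}
There exists a positive integer $m_0$ with the following property. Let $X$ be a normal affine threefold, let $Y\to X$ be its canonical modification and let $S\subset Y$ be an exceptional prime divisor.

Then, for every $m\ge m_0$, there exists an $m$-canonical form on $X$ with a simple pole along $S$ and no other pole on $Y$.

In particular, if the $m$-canonical forms on a normal threefold $X$ extend for one value $m\ge m_0$, then they extend for all $m\ge1$, and $X$ is canonical provided that $K_X$ is $\QQ$-Cartier.
\end{theorem}

For isolated singularities, one plurigenus determines the volume up to a small relative error:

\begin{theorem}\label{t_growth}
There exist constants $m_0$ and $C$ such that, for every normal isolated threefold singularity $(X,x)$ and every $m\ge m_0$,
$$\Big|\gamma_m(X,x)-\frac{m^3}{6}\vol_\gamma(X,x)\Big|\le C\,m^{11/4}\,\vol_\gamma(X,x).$$
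\end{theorem}

The two results combine to give a gap for the volume:

\begin{corollary}\label{c_gap}
There exists $c>0$ such that, if $(X,x)$ is a normal isolated threefold singularity whose canonical modification has $r$ exceptional prime divisors, then $\vol_\gamma(X,x)\ge cr$.

In particular, either $\vol_\gamma(X,x)=0$ or $\vol_\gamma(X,x)\ge c$.
\end{corollary}

The index of $K_Y$ along $S$ is also unbounded (Example \ref{e_index}), so effective base point freeness on $Y$ does not give a uniform degree. Instead, we put a small coefficient on $S$ and pass to a log terminal model. By the gap theorem $S$ survives on this model, and there we bound its multiplicities rather than its indices.

Section \ref{s_pr} collects the facts we need on canonical modifications and on linear systems on surfaces. In Section \ref{s_bound} we bound from below the volume of certain Weil divisors on normal surfaces of bounded multiplicity, and deduce that $K_Y|_S$ is uniformly positive. Section \ref{s_eff} contains the proofs of the statements above and some examples.

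We do not compute the constants, and we make no claim in dimension greater than three.

\section{Preliminary results}\label{s_pr}

\subsection{Notation}
All varieties are complex and all resolutions are projective. Our terminology for pairs is that of \cite{KM}, and $a(E,X,\Delta)$ is the discrepancy of a divisor $E$. Canonical divisors on birational varieties are always defined by the same rational top form.

On a normal projective surface $T$ we use Mumford's pull-back and intersection product for Weil divisors \cite{Sakai}. A divisor is nef, big or pseudo-effective if its pull-back to a resolution is. Divisors on birational surfaces are added and intersected after pulling back to a common resolution, and we omit these pull-backs from the notation. If $D$ lives on a surface birational to $T$, we write $D_T$ for the push-forward to $T$ of its pull-back.

For $Q\in T$, let $F_Q$ be the divisor defined by $\fm_Q\cO_U=\cO_U(-F_Q)$ on a sufficiently high resolution $U$ of $T$. A prime divisor over $T$ has positive coefficient in $F_Q$ if and only if its centre is $Q$, and
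$$F_Q^2=-\mult_QT.$$

\subsection{Canonical modifications}
Every normal variety $X$ has a \emph{canonical modification}, that is, a projective birational morphism $\pi\colon Y\to X$ such that $Y$ is canonical and $K_Y$ is $\pi$-ample \cite[Theorem 1.2]{BCHM}. It is the relative canonical model of any resolution, hence it is unique.

Since $Y$ is canonical, an $m$-canonical form on $X$ is regular on a resolution if and only if it has no pole along the $\pi$-exceptional divisors. If there are no such divisors and $K_X$ is $\QQ$-Cartier, then $K_Y=\pi^*K_X$, and so $Y=X$.

We use the gap theorem of \cite{Jiang} in its sharp form \cite[Theorem 1.4]{LiuXiao}.

\begin{theorem}\label{t_gap}
Let $X$ be a normal threefold such that $K_X$ is $\QQ$-Cartier. If $a(E,X)>-1/13$ for every prime divisor $E$ over $X$, then $X$ is canonical.
\end{theorem}

Forms with poles will be produced by the following standard lifting.

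\begin{lemma}\label{l_lift}
Let $W\to X$ be a resolution of a normal affine variety and let $S'\subset W$ be a prime divisor. Let $M$ be a $\QQ$-divisor on $W$ which is nef over $X$ and has integral coefficient along $S'$. Assume that $S'+\lceil M\rceil-M$ has simple normal crossing support.

Then the restriction map
$$H^0(W,K_W+S'+\lceil M\rceil)\to H^0(S',K_{S'}+\lceil M\rceil|_{S'})$$
is surjective.
\end{lemma}
\begin{proof}
As $W\to X$ is birational, $M$ is big over $X$. Since $X$ is affine, relative Kawamata--Viehweg vanishing gives $H^1(W,K_W+\lceil M\rceil)=0$.
\end{proof}

\subsection{Linear systems on surfaces}

\begin{definition}
Let $M$ be a nef $\QQ$-divisor on a normal projective surface. We denote by $\ell(M)$ the largest number $a$ such that $M\cdot C\ge a$ for all but countably many irreducible curves $C$.
\end{definition}

The numbers $M^2$ and $\ell(M)$ are unchanged by birational pull-back. If $M$ and $M'$ are nef and $M-M'$ is nef, or $\QQ$-linearly equivalent to an effective divisor, then $M^2\ge M'^2$ and $\ell(M)\ge \ell(M')$.

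By a theorem of Ein and Lazarsfeld \cite{EL}, if $x$ is a very general point of a smooth projective surface and $C$ is an irreducible curve of multiplicity $e\ge1$ at $x$, then
\begin{equation}\label{e_EL}
C^2\ge e(e-1).
\end{equation}
The next lemma applies this at many points, following Xu \cite{Xu} and K\"uchle \cite{Kuchle}.

\begin{lemma}\label{l_rr}
Let $V$ be a smooth projective surface, let $s\ge5$ be an integer and let $M$ be a nef $\QQ$-divisor such that $M^2\ge s^3$ and $\ell(M)\ge s^3$. Let $L$ be an integral divisor.
\begin{enumerate}
\item If $L-M$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor, then $|K_V+L|$ defines a birational map and
$$h^0(V,K_V+L)\ge \Big(1-\frac3s\Big)\frac{M^2}{2}.$$
\item If $M-L$ is pseudo-effective, then
$$h^0(V,L)\le\Big(1+\frac5s\Big)^2\,\frac{M^2}{2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1) we replace $M$ by a $\QQ$-linearly equivalent divisor, so that $\lceil M\rceil\le L$. Let $k=\lfloor (1-1/s)M^2/s^2\rfloor$. Then
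$$(1-2/s)M^2\le ks^2\le(1-1/s)M^2.$$
Choose $x_1,\dots,x_k\in V$ so that each $x_j$ is very general on the blow-up of $V$ at the preceding points. Let $E_1,\dots,E_k$ be the exceptional curves.

We claim that $M'=M-s\sum E_i$ is nef. Let $C\subset V$ be an irreducible curve of multiplicity $e_i$ at $x_i$, with $q=\sum e_i^2>0$. If $q\le s^2$, then $M\cdot C\ge s^3\ge s\sum e_i$. Otherwise, let $j$ be the last index with $e_j>0$. Applying \eqref{e_EL} on the blow-up at $x_1,\dots,x_{j-1}$, we get
$$C^2\ge q-e_j\ge q-\sqrt q\ge(1-1/s)q.$$
The Hodge index theorem gives $(M\cdot C)^2\ge ks^2q\ge s^2(\sum e_i)^2$, which proves the claim. Moreover $M'^2>0$.

Kawamata--Viehweg vanishing on a surface requires no normal crossing assumption \cite{Sakai}. Applied to $M'$, it shows that $H^0(V,K_V+\lceil M\rceil)$ surjects onto $\bigoplus_i\cO_V/\fm_{x_i}^{s-1}$. This space has dimension $k\binom s2\ge(1-3/s)M^2/2$.

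The argument above also shows that $M-sE_x$ is nef for every very general point $x$. As $s>4$, the divisor $M-2E_x-2E_y$ is nef and big for any two distinct such points. By vanishing, $|K_V+\lceil M\rceil|$ separates them. This proves (1).

For (2), a member of $|L|$ of multiplicity at least $s+4$ at every $x_i$ would give
$$0\le M'\cdot\Big(L-(s+4)\sum E_i\Big)\le M^2-\Big(1-\frac2s\Big)\Big(1+\frac4s\Big)M^2<0.$$
Hence $h^0(V,L)\le k\binom{s+5}2$, and (2) follows.
\end{proof}

\section{Bounding the volume of exceptional divisors}\label{s_bound}

In this section we show that the canonical divisor of a canonical modification is uniformly positive on every divisor which is contracted to a point.

We begin with a bound on multiplicities. Inequality \eqref{e_north} below is a geometric form of Northcott's inequality for Hilbert coefficients \cite{Northcott}.

\begin{lemma}\label{l_mult}
Let $Z$ be a terminal threefold, let $S\subset Z$ be a $\QQ$-Cartier prime divisor and let $t>0$. Assume that $a(E,Z,tS)\ge0$ for every exceptional divisor $E$ over $Z$.

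Then every point of the normalisation $T$ of $S$ has multiplicity at most $2/t$.
\end{lemma}
\begin{proof}
Let $z\in S$. We may assume that $Z$ is affine and smooth outside $z$. Let $h\colon V\to Z$ be a resolution which is an isomorphism outside $z$ and such that $\fm_z\cO_V=\cO_V(-F)$. We first show that
\begin{equation}\label{e_north}
K_V\cdot F^2\le2.
\end{equation}

Let $H\subset Z$ be defined by a general element of $\fm_z$. Then $h^*H=H'+F$, where $H'$ is smooth and contains no exceptional divisor. Since $Z$ is Cohen--Macaulay, $H$ is normal, and $H'\to H$ is a resolution. Let $D=F|_{H'}$. Then $H^0(\cO_{H'}(-D))$ has codimension one in $H^0(\cO_{H'})=H^0(\cO_H)$.

The sheaf $\cO_{H'}(-D)$ is globally generated. The zero scheme of a general section is finite over $H$, hence affine, so this section induces a surjection $H^1(\cO_{H'})\to H^1(\cO_{H'}(-D))$. It follows that
$$\chi(\cO_D)=1+h^1(\cO_{H'}(-D))-h^1(\cO_{H'})\le1.$$
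As $H'\sim-F$, adjunction gives
$$2\chi(\cO_D)=-(K_V+H'+F)\cdot F\cdot H'=K_V\cdot F^2,$$
and \eqref{e_north} follows.

Write $K_V=h^*K_Z+A$ and $h^*S=S_V+B$, with $A$ and $B$ exceptional. By assumption $A\ge tB$. Since $-F$ is $h$-nef, $F^2\cdot E\ge0$ for every exceptional prime divisor $E$. Therefore
$$-F^2\cdot S_V=F^2\cdot B\le \frac1t\,F^2\cdot A=\frac1t\,F^2\cdot K_V\le\frac2t.$$
The left hand side is the sum of the multiplicities of the ideals $\fm_z\cO_{T,Q}$, over the points $Q\in T$ above $z$. Each term is at least $\mult_QT$.
\end{proof}

Next we consider normal surfaces of bounded multiplicity. The Cartier index of a Weil divisor on such a surface is not bounded, and the following lemma serves as a substitute.

\begin{lemma}\label{l_model}
Let $\mu$ and $v$ be positive integers. There exists $\lambda>0$, depending only on $\mu$ and $v$, with the following property. Let $T$ be a normal projective surface whose points have multiplicity at most $\mu$. Let $V$ be a smooth projective surface birational to $T$, and let $A$ be a very ample divisor on $V$ such that $A_T^2\le v$ and $vA-K_V$ is nef.

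Then $N\cdot A\ge1/\lambda$ for every nef and big integral Weil divisor $N$ on $T$.
\end{lemma}
\begin{proof}
We will construct a nef divisor of bounded degree whose intersection with $N$ is an integer.

Let $V'$ be obtained from $V$ by blowing up points. For a point $p$ of $V'$, possibly infinitely near, let $E_p$ be the total transform of its exceptional curve. The \emph{predecessors} of $p$ over $V'$ are the points which must be blown up for $p$ to appear, and the \emph{depth} of $p$ over $V'$ is their number plus one. If $p'$ is a predecessor of $p$, then $E_p\le E_{p'}$. An integral divisor $D$ on a higher smooth model can be written as
$$D=D_{V'}-\sum_pc_p(D)E_p,\qquad\text{with}\qquad D^2=D_{V'}^2-\sum_pc_p(D)^2.$$
Here $c_p(D)$ is an integer. On a model containing $p$, it equals the multiplicity at $p$ of the push-forward of $D$, minus the coefficient in $D$ of the exceptional curve over $p$.

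\medskip
\emph{Step 1.} Let $\mathcal Q$ be the set of points of $T$ onto which some curve of $V$ is contracted, and let $F=\sum_{Q\in\mathcal Q}F_Q$. We bound the numerical invariants of $F$.

Write $A_T=A+\sum_Q\Theta_Q$, where $\Theta_Q$ is exceptional over $Q\in T$. Then
$$A^2+\sum_Q(-\Theta_Q^2)=A_T^2\le v.$$
For $Q\in\mathcal Q$, the number $A\cdot F_Q=-\Theta_Q\cdot F_Q$ is a positive integer. By the Cauchy--Schwarz inequality,
$$A\cdot F_Q\le(A\cdot F_Q)^2\le\mu\,(-\Theta_Q^2).$$
Hence $\#\mathcal Q\le A\cdot F\le\mu v$ and $F^2\ge-\mu^2v$. The Hodge index theorem gives $F_V^2\le\mu^2v^2$. So, summing over all points over $V$,
$$\sum_pc_p(F)^2\le b,\qquad\text{where } b=\mu^2v(v+1).$$
We call $p$ \emph{marked} if $c_p(F)\ne0$. There are at most $b$ marked points.

\medskip
\emph{Step 2.} We choose a model. For $d\ge0$, let $V_d\to V$ be the blow-up of the marked points of depth at most $d$ and of their predecessors. It consists of at most $bd$ blow-ups. Let $\Sigma_d$ be the set of curves on $V_d$ which are contracted on $T$.

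A curve in $\Sigma_d$ is either exceptional over $V$ or the strict transform of a component of $F_V$. Thus $\#\Sigma_d\le bd+\mu v$, and each of these curves has $A$-degree at most $\mu v$. On $V$, a curve of degree $e$ has self-intersection at least $-2-ve$ by adjunction, and its multiplicities are at most $e$. So the self-intersections of the curves in $\Sigma_d$ are bounded from below in terms of $\mu$, $v$ and $d$. Moreover $D^2\le(A\cdot D)^2$ for every divisor $D$. It follows that the intersection matrix of $A$ and the curves in $\Sigma_d$ lies in a finite set depending only on $\mu$, $v$ and $d$.

Replacing the coefficients of a divisor by their absolute values does not decrease its square. Hence there is a positive integer $a(d)$, depending only on $\mu$, $v$ and $d$, such that any subset of $\Sigma_d$ which is not negative semi-definite supports an effective integral divisor of positive square with coefficients at most $a(d)$. Let
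$$k(d)=\mu+a(d)^2b^2,\qquad d_0=0,\qquad d_{j+1}=d_j+k(d_j).$$
For some $j\le b$, no marked point has depth over $V$ in the interval $(d_j,d_{j+1}]$. Fix such a $j$ and set
$$V'=V_{d_j},\qquad\Sigma=\Sigma_{d_j},\qquad a=a(d_j),\qquad k=k(d_j).$$
Then $d_j$ is bounded in terms of $\mu$ and $v$, and every marked point over $V'$ has depth greater than $k$ over $V'$.

\medskip
\emph{Step 3.} We show that $\Sigma$ is negative semi-definite. Let $\Sigma'$ be the set of components of $F_{V'}$ and let $\Sigma''=\Sigma\setminus\Sigma'$. The curves in $\Sigma''$ are exceptional over $V$, so $\Sigma''$ is negative definite.

Suppose that $D\in\Sigma'$ meets $D''\in\Sigma''$ at a point $p_1$. Let $Q\notin\mathcal Q$ be the image of $D''$ on $T$. Let $p_1,\dots,p_k$ be the successive infinitely near points on the smooth curve $D''$. None of them is marked, so their exceptional curves have positive coefficient in $F$. These curves therefore lie over $\mathcal Q$ and have coefficient zero in $F_Q$. On the other hand, $D''$ has positive coefficient in $F_Q$ and passes through every $p_i$. Hence $c_{p_i}(F_Q)\ge1$ for all $i$. Since $(F_Q)_V=0$, we get $k\le-F_Q^2\le\mu$, a contradiction. Thus no curve in $\Sigma'$ meets a curve in $\Sigma''$.

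Suppose now that $\Sigma'$ is not negative semi-definite. Then there is an effective integral divisor $G_0\le aF_{V'}$ with $G_0^2\ge1$. For each marked point $p$ over $V'$, choose distinct predecessors $p(1),\dots,p(k)$ over $V'$, and let
$$R=\frac ak\sum_p|c_p(F)|\sum_{i=1}^kE_{p(i)}.$$
As $E_{p(i)}\ge E_p$, we have $G_0-R\le aF$. The triangle inequality gives $\sqrt{-R^2}\le ab/\sqrt k<1$, so $(G_0-R)^2>0$. In addition, $G_0-R$ has positive intersection with an ample divisor on $V'$. Hence $G_0-R$ is big, and so is $F$. This is impossible, because $F$ is exceptional over $T$.

\medskip
\emph{Step 4.} There exists a nef integral divisor $G\not\equiv0$ on $V'$ such that $G\cdot D=0$ for all $D\in\Sigma$. Indeed, if $\Sigma$ is negative definite, we take a multiple of the divisor $A+\sum_{D\in\Sigma} x_DD$ which is orthogonal to $\Sigma$; its coefficients $x_D$ are non-negative. Otherwise, we take a non-zero integral vector in the kernel of the intersection matrix of $\Sigma$ and replace its entries by their absolute values. By Step 3, the result still lies in the kernel. In both cases, Step 2 allows us to choose $G$ so that $2A\cdot G<\lambda$, where $\lambda$ depends only on $\mu$ and $v$.

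The coefficients of $N_{V'}$ outside $\Sigma$ are integers. Hence $N\cdot G=N_{V'}\cdot G$ is an integer, and it is positive because $N$ is big. Finally, $\lambda A-G$ has positive square and positive intersection with $A$, so it is big. Therefore $\lambda N\cdot A\ge N\cdot G\ge1$.
\end{proof}

Birkar \cite{Birkar} proved effective birationality for nef and big integral divisors $N$ such that $N-K$ is pseudo-effective, on $\varepsilon$-log canonical varieties. We need a surface version in which the singularities need not be log canonical. As in his work and in \cite{HM,Takayama,Tsuji}, the proof passes to a bounded birational model.

\begin{proposition}\label{p_surface}
Let $\mu$ be a positive integer. There exists $\delta(\mu)>0$ with the following property. Let $T$ be a normal projective surface whose points have multiplicity at most $\mu$. Let $N$ be a nef and big integral Weil divisor such that $N-K_T$ is pseudo-effective.

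Then $N^2\ge\delta(\mu)$ and $\ell(N)\ge\delta(\mu)$.
\end{proposition}
\begin{proof}
Let $\nu=\sqrt{N^2}$. Let $U\to T$ be a resolution on which $F_Q$ is defined for every singular point $Q$. We first show that
\begin{equation}\label{e_ell}
\ell(N)\ge\min\{1,\nu/\sqrt\mu\}.
\end{equation}
Let $C\subset T$ be an irreducible curve with strict transform $C'\subset U$. Discarding countably many curves, we may assume that $C'^2\ge0$ and $N\cdot C>0$. If $C$ lies in the smooth locus, then $N\cdot C\ge1$. If $C$ contains a singular point $Q$, let $\Theta$ be the part of the pull-back of $C$ which lies over $Q$. Then
$$1\le C'\cdot F_Q=-\Theta\cdot F_Q\le\sqrt{\mu\,(-\Theta^2)}.$$
Thus $C^2\ge-\Theta^2\ge1/\mu$, and the Hodge index theorem gives $N\cdot C\ge\nu/\sqrt\mu$. This proves \eqref{e_ell}.

It remains to bound $\nu$ from below, and we may assume that $\nu\le1$. Let
$$m=\lceil125\sqrt\mu/\nu\rceil\qquad\text{and}\qquad w=125\sqrt\mu+2,$$
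so that $(m+1)\nu\le w$. By \eqref{e_ell} and Lemma \ref{l_rr} with $s=5$, the system $|K_U+\lceil mN_U\rceil|$ defines a birational map onto a surface $V_0$. Let $H$ be a hyperplane section of $V_0$. Then $H_T$ is nef and $K_T+mN-H_T$ is linearly equivalent to an effective divisor. Hence $(m+1)N-H_T$ is pseudo-effective, and
$$\deg V_0=H^2\le H_T^2\le(m+1)^2\nu^2\le w^2.$$

Non-degenerate projective surfaces of degree at most $w^2$ form a bounded family. By resolution of singularities and Noetherian induction, there is a positive integer $c$, depending only on $w$, such that $V_0$ has a resolution $V$ with a very ample divisor $A$ for which $|cH-A|\ne\emptyset$ and $cA-K_V$ is ample. Then $A_T$ is nef and $c(m+1)N-A_T$ is pseudo-effective, so
$$A_T^2\le c^2w^2\qquad\text{and}\qquad N\cdot A\le c(m+1)\nu^2\le cw\nu.$$
Lemma \ref{l_model}, with $v=\lceil c^2w^2\rceil$, gives $\nu\ge1/(\lambda cw)$.
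\end{proof}

The bound on the multiplicities cannot be dropped.

\begin{example}
Let $T=\mathbb P(1,1,r)$ and let $N$ be the ample generator of its class group. Then $N-K_T$ is ample and $N^2=1/r$. The vertex of $T$ has multiplicity $r$.
\end{example}

We now return to threefolds. The contraction of a divisor with small coefficient in the next proof is in the spirit of the reduction to extremely non-canonical singularities in \cite{Jiang}.

\begin{proposition}\label{p_positive}
There exists $\delta\in(0,1]$ with the following property. Let $Y\to X$ be the canonical modification of a normal threefold and let $S\subset Y$ be a prime divisor which is contracted to a point $x\in X$. Let $P$ be the pull-back of $K_Y$ to a resolution of $S$.

Then $P^2\ge\delta$ and $\ell(P)\ge\delta$.
\end{proposition}
\begin{proof}
We may assume that $X$ is affine. Let $W\to Y$ be a resolution on which the strict transform $S_W$ of $S$ is smooth, and let $t=1/14$. By \cite[Theorem 1.2]{BCHM}, the pair $(W,tS_W)$ has a $\QQ$-factorial log terminal model $W\dashrightarrow Z$ over $X$, and a log canonical model $Z\to Y'$ over $X$.

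We claim that $S_W$ is not contracted on $Y'$. Otherwise $K_{Y'}$ is $\QQ$-Cartier and ample over $X$, and
$$a(E,Y')\ge a(E,W,tS_W)\ge-t$$
for every divisor $E$. Theorem \ref{t_gap} implies that $Y'$ is canonical. Thus $Y'=Y$, which is absurd because $S$ is a divisor on $Y$.

Let $S_Z$ be the strict transform of $S$ on $Z$ and let $T$ be its normalisation. It is projective, as it lies over $x$. If $E$ is exceptional over $Z$, then $a(E,Z,tS_Z)\ge a(E,W,tS_W)$. The right hand side is positive if $E$ is exceptional over $W$. If $E$ is a divisor on $W$, it is zero and the inequality is strict. Hence $Z$ is terminal, and by Lemma \ref{l_mult} the points of $T$ have multiplicity at most $28$.

Since $Z$ has isolated singularities,
$$N=(14K_Z+S_Z)|_T$$
is the class of an integral Weil divisor. It is nef, and it is big by the claim. Let $f$ be a non-zero regular function on $X$ which vanishes at $x$, and let $e=\ord_Sf>0$. The divisor $\dv_Z(f)-eS_Z$ is effective and does not contain $S_Z$, so $-S_Z|_T$ is pseudo-effective. By adjunction, $(K_Z+S_Z)|_T=K_T+\Gamma$, where $\Gamma\ge0$ is the conductor. Therefore
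$$N-K_T\sim_\QQ\frac{13}{14}\,(N-S_Z|_T)+\Gamma$$
is pseudo-effective. By Proposition \ref{p_surface}, both $N^2$ and $\ell(N)$ are at least $\delta(28)$.

We now compare $N$ with $P$. Let $W'$ be a resolution dominating $W$ and $Z$, on which the strict transform $S'$ of $S$ is smooth. Let $p\colon W'\to Y$ and $q\colon W'\to Z$ be the induced morphisms. The divisor
$$D=q^*(K_Z+tS_Z)-\frac te\dv(f)$$
is nef over $X$. Since $q^*(K_Z+tS_Z)$ is at most the pull-back of $K_W+tS_W$, we have $p_*D\le K_Y$, with equality along $S$. By the negativity lemma \cite[Lemma 3.39]{KM}, the divisor $p^*K_Y-D$ is effective, and it does not contain $S'$. Restricting to $S'$, we see that $P-\frac1{14}N$ is $\QQ$-linearly equivalent to an effective divisor. Hence $P^2\ge N^2/196$ and $\ell(P)\ge\ell(N)/14$.
\end{proof}

\section{Effective growth of local plurigenera}\label{s_eff}

From now on, $\delta$ is the constant of Proposition \ref{p_positive} and
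$$m_0=1+\lceil34^4/\delta\rceil.$$

\begin{proof}[Proof of Theorem \ref{t_main}]
Let $p\colon W\to Y$ be a log resolution of $(Y,S)$ and let $S'$ be the strict transform of $S$. Let $M=(m-1)p^*K_Y$ and $L=\lceil M\rceil|_{S'}$. Then
$$p_*(K_W+S'+\lceil M\rceil)=mK_Y+S.$$
So a section of $K_W+S'+\lceil M\rceil$ which does not vanish on $S'$ is a form with the required pole. By Lemma \ref{l_lift}, it suffices to show that $H^0(S',K_{S'}+L)\ne0$.

If $S$ is contracted to a point, this follows from Proposition \ref{p_positive} and Lemma \ref{l_rr}(1) with $s=5$.

Otherwise $S$ maps onto an affine curve. Let $C$ be a component of a general fibre of $S'$ over this curve. A canonical threefold is Gorenstein outside a finite set, and $p(C)$ avoids this set. Hence $p^*K_Y\cdot C\ge1$ and
$$(K_{S'}+L)\cdot C\ge2g(C)-2+m-1\ge2g(C).$$
Thus the direct image of $\cO_{S'}(K_{S'}+L)$ on the affine curve is non-zero, and it has a non-zero global section.

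The last assertion is local on $X$. If the $m$-canonical forms extend for some $m\ge m_0$, then $Y\to X$ has no exceptional divisors. As recalled in Section \ref{s_pr}, all pluricanonical forms then extend, and $X=Y$ if $K_X$ is $\QQ$-Cartier.
\end{proof}

The singularity which attains the gap in \cite[Example 1.5]{LiuXiao} shows that Theorem \ref{t_main} requires $m_0\ge16$.

\begin{example}
Let $X$ be the quotient singularity $\frac1{13}(3,4,5)$. The only divisor of negative discrepancy is the exceptional divisor $E$ of the blow-up with these weights. Let $k=3a+4b+5c$. The form
$$x^ay^bz^c(dx\wedge dy\wedge dz)^{\otimes m}$$
is invariant if and only if $k\equiv m \pmod{13}$, and its order along $E$ is then $(k-m)/13$. Since $k\neq1,2$, we find that $\gamma_{13}=1$, while $\gamma_m=0$ for all other $m\le15$.
\end{example}

The next example shows that the index of the canonical modification is unbounded along the exceptional divisor.

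\begin{example}\label{e_index}
Let $r\ge2$, let $X$ be the quotient singularity $\frac1{2r+1}(1,1,r)$ and let $Y\to X$ be the blow-up with these weights. Its exceptional divisor $S\simeq\mathbb P(1,1,r)$ has discrepancy $-(r-1)/(2r+1)$, so $K_Y$ is ample over $X$. The only singular point of $Y$ lies on $S$ and is terminal of type $\frac1r(1,1,-1)$. Hence $Y$ is the canonical modification of $X$, and it has index $r$.
\end{example}

We deduce Theorem \ref{t_growth} from a direct comparison of two plurigenera.

\begin{proposition}\label{p_compare}
Let $(X,x)$ be a normal isolated threefold singularity. Let $s\ge34$ and $m,n\ge1+s^4/\delta$ be integers.

Then
$$\frac{\gamma_m(X,x)}{m^3}\ge\Big(1-\frac{17}s\Big)\frac{\gamma_n(X,x)}{n^3}.$$
\end{proposition}
\begin{proof}
We may assume that $X$ is affine and smooth outside $x$. Let $S_1,\dots,S_r$ be the exceptional prime divisors of the canonical modification $Y\to X$. They all lie over $x$. For $j\ge0$, let
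$$U_i(m,j)=\{\sigma\in H^0(X,mK_X)\mid\ord_{S_i}\sigma\ge-j,\ \ord_{S_l}\sigma\ge0\text{ for }l>i\},$$
where the orders are those of $\sigma$ as a rational $m$-canonical form on $Y$. Then $U_1(m,0)$ is the space of forms which extend. The union $\bigcup_jU_i(m,j)$ is $U_{i+1}(m,0)$ if $i<r$, and it is $H^0(X,mK_X)$ if $i=r$. Hence
$$\gamma_m=\sum_{i=1}^r\sum_{j\ge1}g_i(m,j),\qquad\text{where}\quad g_i(m,j)=\dim\frac{U_i(m,j)}{U_i(m,j-1)}.$$
Let
$$\alpha=\frac{(s-1)(m-1)}{sn}\qquad\text{and}\qquad\beta=\Big(1-\frac3s\Big)\Big(1+\frac5s\Big)^{-2}.$$
We claim that, for all $i$ and all positive integers $j$ and $k$ with $k-1\le\alpha j$,
\begin{equation}\label{e_claim}
g_i(m,k)\ge\beta\alpha^2\,g_i(n,j).
\end{equation}

Granting the claim, apply it with $j=\lceil u\rceil$ and $k=\lceil\alpha u\rceil$, integrate over $u\in(0,\infty)$ and sum over $i$. This gives $\gamma_m\ge\beta\alpha^3\gamma_n$. Since $\beta\ge1-13/s$ and $\alpha^3\ge(1-4/s)m^3/n^3$, the proposition follows.

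To prove \eqref{e_claim}, we may assume that $h=g_i(n,j)$ is positive. Let $\omega$ be the rational form which defines our canonical divisors. Choose rational functions $\phi_1,\dots,\phi_h$ such that the forms $\phi_a\omega^{\otimes n}$ give a basis of $U_i(n,j)/U_i(n,j-1)$. Let $f$ be a non-zero regular function vanishing at $x$. Let $p\colon W\to Y$ be a resolution on which the $\phi_a$ generate an invertible sheaf $\cO_W(B)$. We may assume that $B$, $\dv(f)$ and the exceptional divisors over $X$ together have simple normal crossing support. Let $S'$ be the strict transform of $S_i$ and let $P=p^*K_Y|_{S'}$.

The divisor $B$ is globally generated, and the $\phi_a$ restrict to linearly independent sections of $B|_{S'}$. The coefficient of $B-nK_W$ along $S'$ is $j$. Its coefficient is non-positive along $S_l$ for $l>i$, and along every divisor which is not exceptional over $X$. Let
$$M=\frac{m-1}s\,p^*K_Y+\alpha B-\frac{\alpha j-(k-1)}{\ord_{S_i}f}\,\dv(f).$$
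Then $M$ is nef over $X$. Since $(m-1)/s+\alpha n=m-1$, the coefficient of $M-(m-1)K_W$ is $k-1$ along $S'$, and it is non-positive along the other divisors just listed.

Consequently, the sections of $K_W+S'+\lceil M\rceil$ are forms in $U_i(m,k)$. Such a form lies in $U_i(m,k-1)$ exactly when the section vanishes on $S'$. By Lemma \ref{l_lift},
$$g_i(m,k)\ge h^0(S',K_{S'}+\lceil M\rceil|_{S'}).$$

Consider on $S'$ the nef divisor
$$R=\frac n{s-1}\,P+B|_{S'},\qquad\text{so that}\qquad \alpha R=\frac{m-1}s\,P+\alpha B|_{S'}\sim_\QQ M|_{S'}.$$
In both $R$ and $\alpha R$, the coefficient of $P$ is at least $s^3/\delta$. By Proposition \ref{p_positive}, both divisors satisfy the hypotheses of Lemma \ref{l_rr}. The two parts of that lemma give
$$g_i(m,k)\ge\Big(1-\frac3s\Big)\frac{\alpha^2R^2}2\qquad\text{and}\qquad h\le h^0(S',B|_{S'})\le\Big(1+\frac5s\Big)^2\,\frac{R^2}2.$$
This proves \eqref{e_claim}.
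\end{proof}

\begin{proof}[Proof of Theorem \ref{t_growth}]
Let $m\ge m_0$ and let $s=\lfloor(\delta(m-1))^{1/4}\rfloor$, so that $s\ge34$. We apply Proposition \ref{p_compare} to $(m,n)$ and to $(n,m)$, and let $n$ tend to infinity. Since $(1-17/s)^{-1}\le1+34/s$, we obtain
\begin{equation}\label{e_final}
\Big(1-\frac{17}s\Big)\vol_\gamma(X,x)\le\frac{6\gamma_m(X,x)}{m^3}\le\Big(1+\frac{34}s\Big)\vol_\gamma(X,x).
\end{equation}
As $1/s$ is at most a universal multiple of $m^{-1/4}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_gap}]
Theorem \ref{t_main} gives $r$ forms of degree $m_0$ with poles along distinct divisors. They are linearly independent modulo the forms which extend, so $\gamma_{m_0}(X,x)\ge r$. By \eqref{e_final}, we get $\vol_\gamma(X,x)\ge3r/m_0^3$. If $r=0$, then all pluricanonical forms extend and the volume is zero.
\end{proof}

\begin{thebibliography}{BCHM10}

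\bibitem[Bir23]{Birkar}
C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023).

\bibitem[BCHM10]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[CH09]{ChenHacon}
J.~A.~Chen and C.~Hacon, \emph{On the geography of threefolds of general type}, J. Algebra \textbf{321} (2009).

\bibitem[CI98]{ChenIshii}
H.~Chen and S.~Ishii, \emph{On $-K^2$ for normal surface singularities}, Internat. J. Math. \textbf{9} (1998).

\bibitem[EL93]{EL}
L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993).

\bibitem[Ful11]{Fulger}
M.~Fulger, \emph{Local volumes on normal algebraic varieties}, arXiv:1105.2981.

\bibitem[HM06]{HM}
C.~Hacon and J.~M\textsuperscript{c}Kernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006).

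\bibitem[Ish90]{Ishii}
S.~Ishii, \emph{The asymptotic behavior of plurigenera for a normal isolated singularity}, Math. Ann. \textbf{286} (1990).

\bibitem[Jia19]{Jiang}
C.~Jiang, \emph{A gap theorem for minimal log discrepancies of non-canonical singularities in dimension three}, arXiv:1904.09642.

\bibitem[Kn\"o73]{Knoller}
F.~W.~Kn\"oller, \emph{2-dimensionale Singularit\"aten und Differentialformen}, Math. Ann. \textbf{206} (1973).

\bibitem[KM98]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[K\"uc96]{Kuchle}
O.~K\"uchle, \emph{Multiple point Seshadri constants and the dimension of adjoint linear series}, Ann. Inst. Fourier \textbf{46} (1996).

\bibitem[LX19]{LiuXiao}
J.~Liu and L.~Xiao, \emph{An optimal gap of minimal log discrepancies of threefold non-canonical singularities}, arXiv:1909.08759.

\bibitem[Nor60]{Northcott}
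D.~G.~Northcott, \emph{A note on the coefficients of the abstract Hilbert function}, J. London Math. Soc. \textbf{35} (1960).

\bibitem[Oku98]{Okuma}
T.~Okuma, \emph{The pluri-genera of surface singularities}, Tohoku Math. J. \textbf{50} (1998).

\bibitem[Sak84]{Sakai}
F.~Sakai, \emph{Weil divisors on normal surfaces}, Duke Math. J. \textbf{51} (1984).

\bibitem[Tak06]{Takayama}
S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006).

\bibitem[Tsu06]{Tsuji}
H.~Tsuji, \emph{Pluricanonical systems of projective varieties of general type I}, Osaka J. Math. \textbf{43} (2006).

\bibitem[Xu94]{Xu}
G.~Xu, \emph{Curves in $\mathbb P^2$ and symplectic packings}, Math. Ann. \textbf{299} (1994).

\end{thebibliography}

\end{document}
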